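\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\etBr}{\textup{\'et},\mathrm{Br}}
\newcommand{\inv}{\mathrm{inv}}

\newcounter{item}[section]
\renewcommand{\theitem}{\thesection.\arabic{item}}
\newcommand{\nsec}[1]{\bigskip\refstepcounter{section}\par{\bf\thesection. #1}\par\nopagebreak}
\newcommand{\npar}[1]{\medskip\refstepcounter{item}\par{\bf\theitem\ \ #1}\ }
\newcommand{\pf}{\smallskip\par{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\par}

\begin{document}

{\footnotesize\noindent Running head: Simply connected surfaces and the Hasse principle\hfill December 2026

\noindent Math.\ Subj.\ Class.\ (2020): 14G12, 14F22, 11G35, 11D75}

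\vspace{15mm}

\begin{center}
{\Large Simply connected surfaces beyond\\[1ex] the Brauer--Manin obstruction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}
{\small {\bf Abstract.} Smeets deduced from the $abc$ conjecture that there is a simply connected fourfold whose lack of rational points is not explained by the Brauer--Manin obstruction. We obtain such an example in dimension two, the smallest possible, over any number field $k$ that satisfies an $abc$ inequality with some exponent. (A proof of the $abc$ conjecture for all number fields was announced in 2026.) The surfaces are given by explicit equations. That they are simply connected and have non-empty Brauer--Manin set is proved without any hypothesis.

Under the same assumption, the \'etale Brauer--Manin obstruction is insufficient for surfaces with ample canonical class and with the fundamental group of any given smooth projective variety that has a $k$-point. In particular, every finite group occurs.}
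\end{quote}

\bigskip

{\bf Introduction.}

\medskip

The known general methods for showing that a variety has no rational point combine local conditions, reciprocity laws and unramified covers. We are interested in two questions: ``When a variety has no unramified covers, do the first two methods suffice?'' and, if not, ``In which dimension do they start to fail?''

To make this precise, let $X$ be a smooth projective geometrically integral variety over a number field $k$. There are inclusions
$$X(k)\subseteq X(\A_k)^{\etBr}\subseteq X(\A_k)^{\Br}\subseteq X(\A_k).$$
The last set consists of the adelic points. The Brauer--Manin set $X(\A_k)^{\Br}$ is cut out by global reciprocity, and the \'etale Brauer--Manin set $X(\A_k)^{\etBr}$ is obtained by applying reciprocity to all finite \'etale covers (see \ref{conv}). The latter also accounts for descent under linear algebraic groups (\cite{Dem}, \cite{Sk09}) and for the \'etale homotopy obstruction (\cite{HSch}).

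Skorobogatov \cite{Sk99} found a surface with $X(k)=\emptyset$ and $X(\A_k)^{\Br}\neq\emptyset$, and Poonen \cite{Po10} found a threefold with $X(k)=\emptyset$ and $X(\A_k)^{\etBr}\neq\emptyset$. Surfaces with the second property were then constructed by Harpaz and Skorobogatov \cite{HS} and by Colliot-Th\'el\`ene, P\'al and Skorobogatov \cite{CPS}. All of these map onto a curve of positive genus, so they are far from simply connected.

Simply connected examples are harder to come by. Sarnak and Wang \cite{SW} and Poonen \cite{Po01} derived examples of dimension at least three from Lang's conjectures. Smeets \cite{Sm} derived a fourfold from the $abc$ conjecture, and Kebekus, Pereira and Smeets \cite{KPS} obtained an unconditional fourfold over a global function field. At the other end, a simply connected curve is a conic and satisfies the Hasse principle, and the Brauer--Manin obstruction is conjectured to be the only one for rational surfaces and for K3 surfaces (see \cite{CS}). As far as we know, no simply connected surface had been shown to escape the obstruction over a number field, even granting the $abc$ conjecture.

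\medskip

Say that $k$ satisfies {\sl weak $abc$} if the $abc$ inequality holds over $k$ with some exponent, however large (\ref{abc}). Our first main theorem (\ref{main}) states: {\sl if $k$ satisfies weak $abc$, then there is a smooth projective simply connected surface $X$ over $k$ with $X(k)=\emptyset$ and $X(\A_k)^{\Br}\neq\emptyset$.} Over $\Q$, any exponent below $5/3$ allows us to use the equation displayed in \ref{example}.

The surface is fibred in curves over $\PP^1$, and its fibres play three roles. One fibre is a union of rational curves that has no rational point, but all of whose adelic points are orthogonal to its Brauer group (Section \ref{curve}). Another is homeomorphic to a sphere. Finally, there are degenerate fibres that impose the following condition on a rational point: the order to which it meets such a fibre at a prime must be a multiple of $d$ or of $e$, where $d$ and $e$ are two large integers (Section \ref{family}). Because $d$ and $e$ are coprime, these fibres give rise to no unramified cover, and the surface is simply connected (Section \ref{surfaces}). Because $d$ and $e$ are large, weak $abc$ confines the rational points to finitely many fibres, and a quadratic base change disposes of those (Section \ref{points}).

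Our second main theorem (\ref{groups}) shows that the fundamental group places no restriction on the phenomenon: {\sl if $k$ satisfies weak $abc$ and $Z$ is a smooth projective geometrically integral variety with a $k$-point, then there is a surface with ample canonical class and the same fundamental group as $Z$, which has no $k$-point and has non-empty \'etale Brauer--Manin set.}

\medskip

{\bf Remarks.} (i) A proof of the $abc$ conjecture over every number field has been announced by OpenAI, and is used in \cite{BB}. Granting it, both theorems hold for all $k$. We have not verified that proof, so we keep weak $abc$ as an explicit hypothesis. We do not know how to avoid it; Section \ref{discussion} says what remains true without it.

(ii) Several ideas come from earlier work. Confining all rational points to one bad fibre is Poonen's strategy \cite{Po10}, and using a singular curve as that fibre is due to Harpaz and Skorobogatov \cite{HS}. Simply connected surfaces with fibres all of whose components are multiple were introduced by Campana \cite{Ca}, with further examples by Stoppino \cite{St}. Their use against the Brauer--Manin obstruction is due to Smeets \cite{Sm}, who multiplies such a surface over the base with a second family. What is new here is a single family of curves that contains all the required fibres, with multiplicities as large as we please. This lowers the dimension from four to two, and it is also why any exponent in the $abc$ inequality suffices.

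(iii) A reader who only wants the example over $\Q$ can take $\ell=3$ and $c=19$ throughout, and stop after \ref{main}.

\nsec{A singular curve without obstruction.}\label{curve}

\npar{Conventions.}\label{conv} Throughout, $k$ is a number field with a fixed embedding in $\CC$, and fundamental groups are those of the spaces of complex points. We identify a finite place $v$ of $k$ with its valuation, normalized to have value group $\Z$, and write $\mathrm{N}v$ for the order of its residue field.

For a projective $k$-scheme $V$, put $\Br(V)=H^2_{\textup{\'et}}(V,\mathbf{G}_m)$ and $V(\A_k)=\prod_vV(k_v)$. The set $V(\A_k)^{\Br}$ consists of the families $(Q_v)$ such that $\sum_v\inv_v\,\alpha(Q_v)=0$ for all $\alpha\in\Br(V)$. It is functorial in $V$. An adelic point lies in $V(\A_k)^{\etBr}$ if, for every torsor $Y\to V$ under a finite $k$-group $G$, it lifts to $Y^\sigma(\A_k)^{\Br}$ for some twist $Y^\sigma$ by a class $\sigma\in H^1(k,G)$. See \cite{CS} for details.

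\npar{Choice of constants.}\label{const} Fix an odd prime $\ell$ and a prime $c\equiv1\pmod{\ell^2}$, both unramified in $k$. By Dirichlet's theorem, such a $c$ exists for every $\ell$. Put
$$d=2\ell-1,\qquad e=2\ell+1,\qquad N=de.$$
The integers $d$ and $e$ are odd and coprime. Define binary forms of degrees $d$ and $e$ by
\begin{align*}
f(Y,Z)&=(Y^\ell-cZ^\ell)(Y^{\ell-1}+Y^{\ell-2}Z+\dots+Z^{\ell-1}),\\
P(x,z)&=f(x,z)\,(x^2-cz^2).
\end{align*}
Both are monic in the first variable, and $f(Y,1)$ is separable. Let $\zeta$ be a primitive $\ell$-th root of unity.

\npar{Lemma.}\label{roots} {\sl The polynomial $f(Y,1)$ has a root in every completion of $k$. Neither $f(Y,1)$ nor $P(x,1)$ has a root in $k$.}

\pf For the first claim it suffices to treat the completions of $\Q$. There is a real root because $\ell$ is odd. If $p\equiv1\pmod\ell$, which includes $p=c$, then $\zeta\in\Q_p$. If $p\not\equiv0,1\pmod\ell$, then every unit of $\Z_p$ is an $\ell$-th power, and $c$ is a unit. Finally, $c\in1+\ell^2\Z_\ell=(1+\ell\Z_\ell)^\ell$.

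A root of $P(x,1)$ generates a field that is ramified at $\ell$ or at $c$, so it does not lie in $k$. The roots of $f(Y,1)$ are among these. \eop

\medskip

Polynomials of this kind are classical; $(Y^3-19)(Y^2+Y+1)$ appears in \cite{BeBi}.

\npar{The curve $C$.}\label{defC} Write points of the total space of $\cO(e)$ on $\PP^1$ as $(x:z:y)$, where $(x,z)\neq(0,0)$ and $y$ has weight $e$. In this space, consider the projective curve
$$C\ :\ f\bigl(y,P(x,z)\bigr)=0.$$
It is reduced. Geometrically, it is the union of the $d$ sections
$$\Lambda_\gamma\ :\ y=\gamma P(x,z),\qquad f(\gamma,1)=0.$$
Every $\Lambda_\gamma$ passes through all points with $y=P=0$, and $C$ is smooth elsewhere. The curve is a variant of the bipartite curves of \cite{HS}.

\npar{Proposition.}\label{propC} {\sl We have $C(k)=\emptyset$ and $C(\A_k)^{\Br}=C(\A_k)\neq\emptyset$.}

\pf A $k$-point with $P\neq0$ gives the root $y/P$ of $f(Y,1)$. A $k$-point with $P=0$ gives a root of $P(x,1)$. By \ref{roots}, neither exists.

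Let $v$ be a place and $\gamma\in k_v$ a root of $f(Y,1)$. Then $P(\gamma,1)=0$, so $O_v=(\gamma:1:0)$ lies in $C(k_v)$. Hence $C(\A_k)\neq\emptyset$.

Let $\alpha\in\Br(C)$. We claim that for every field $K\supseteq k_v$ and every $Q\in C(K)$,
\begin{equation}
\alpha(Q)=\alpha(O_v)\quad\mbox{in }\Br(K).\tag{\ref{propC}.1}
\end{equation}
Indeed, $Q$ lies on a section $\Lambda_{\gamma'}$ with $\gamma'\in K$: take $\gamma'=y/P$ if $P$ does not vanish at $Q$, and $\gamma'=\gamma$ otherwise. This section is a copy of $\PP^1_K$ that also contains $O_v$. Since $\Br(\PP^1_K)=\Br(K)$, the claim follows.

By (\ref{propC}.1), the sum $s=\sum_v\inv_v\,\alpha(Q_v)$ is the same for all adelic points $(Q_v)$. Let $k'/k$ be a finite extension and $R\in C(k')$. If $v'$ is a place of $k'$ above $v$, then (\ref{propC}.1) gives
$$\inv_{v'}\,\alpha(R)=[k'_{v'}:k_v]\,\inv_v\,\alpha(O_v).$$
Summing over all $v'$ and using reciprocity for $k'$, we find $[k':k]\,s=0$. The curve $C$ has points over $k(c^{1/\ell})$ and over $k(\zeta)$. The first field has degree $\ell$ over $k$, and the degree of the second divides $\ell-1$. Hence $s=0$. \eop

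\npar{Corollary.}\label{etale} {\sl Let $p:V\to Z$ be a morphism of smooth projective geometrically integral $k$-varieties that induces an isomorphism of fundamental groups. Suppose that $V$ contains a copy of $C$ which $p$ maps to a point $z_0\in Z(k)$. Then $V(\A_k)^{\etBr}\neq\emptyset$. In particular, this holds for every simply connected $V$ containing $C$.}

\pf The map $p$ induces an isomorphism of geometric \'etale fundamental groups, and therefore of arithmetic ones. So every torsor $Y\to V$ under a finite $k$-group is the pull-back of a torsor $T\to Z$. Let $\sigma$ be the class of the fibre of $T$ above $z_0$. Then $T^\sigma$ has a $k$-point above $z_0$, so $Y^\sigma\to V$ has a section over $C$. By \ref{propC} and functoriality, this section maps $C(\A_k)$ into $Y^\sigma(\A_k)^{\Br}$. Thus $C(\A_k)\subseteq V(\A_k)^{\etBr}$. For the last statement, take $Z=\mathrm{Spec}\,k$. \eop

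\nsec{A family of curves with three degenerate fibres.}\label{family}

\npar{The equation.}\label{equation} Put
$$\delta=\delta(t)=(1-t)(1+t)(1+2t),\qquad b=3d+7,\qquad M=db-3(d+2),$$
and define $F\in\Z[t,x,z,y]$ by
\begin{align*}
F&=y^d-\delta x^N-\delta^{d+1}z^N+\delta^{d+2}G,\\
G&=f(y,P)-y^d+x^N+z^N+t^Mx^{N-1}z+t^{M-1}z^N.
\end{align*}
The polynomial $F$ is monic of degree $d$ in $y$. The coefficient of $y^{d-i}$ is a form of degree $ie$ in $(x,z)$, and has degree at most $ib$ in $t$. So $F=0$ defines a surface $\cY$ in the total space of $\cO(e,b)$ on $\PP^1\times\PP^1$, finite and flat over $\PP^1\times\PP^1$. In particular $\cY$ is projective, and flat over the $t$-line. We write $\cY_t$ for the fibre above $t\in\PP^1$, and call the fibres above the three zeros of $\delta$ {\sl degenerate}.

\npar{Lemma.}\label{fibres} {\sl \textup{(i)} We have $\cY_0=C$, and $\cY$ is smooth along $\cY_0$.

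\textup{(ii)} The curve $\cY_\infty$ is geometrically integral, $\cY_\infty(\CC)$ is homeomorphic to a sphere, and $\cY$ is smooth along $\cY_\infty$.

\textup{(iii)} Over $\CC$, every fibre that is not degenerate has a smooth point.}

\pf By flatness, $\cY$ is smooth at every smooth point of a fibre. So in (i) and (ii) we only need to test the singular points of the fibre.

(i) Since $\delta(0)=1$, setting $t=0$ in $F$ gives $f(y,P)$. A singular point of $C$ has the form $(\xi:1:0)$ with $P(\xi,1)=0$. At such a point, $G=\xi^N+1$ for $t=0$. As $\delta'(0)=2$ and $M>2$, we get there
$$\frac{\partial F}{\partial t}=2\bigl(-\xi^N-(d+1)+(d+2)(\xi^N+1)\bigr)=2\bigl((d+1)\xi^N+1\bigr).$$
This is non-zero because $\xi$ is an algebraic integer.

(ii) Near $t=\infty$ use the coordinates $s=1/t$ and $\eta=s^by$. Put $\rho(s)=s^3\delta(1/s)$, so that $\rho(0)=-2$. For $0<i<d$, the coefficient of $y^{d-i}$ in $F$ has degree at most $3d+6<b$ in $t$. Hence
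$$s^{db}F\equiv\eta^d+\rho(s)^{d+2}\bigl(x^{N-1}z+sz^N\bigr)\pmod{(s\eta,\ s^2)}.$$
So $\cY_\infty$ is the curve $\eta^d=2^{d+2}x^{N-1}z$. Since $\gcd(d,N-1)=1$, it is geometrically integral, and the map
$$\tau\longmapsto(\tau^d:1:2^{(d+2)/d}\tau^{N-1})$$
extends to a continuous bijection $\PP^1(\CC)\to\cY_\infty(\CC)$, which is then a homeomorphism. The only singular point of $\cY_\infty$ is $(0:1:0)$. There, the derivative of the equation with respect to $s$ is $-2^{d+2}\neq0$.

(iii) The fibres above $0$ and $\infty$ are reduced. So let $t\in\CC$ with $t\,\delta(t)\neq0$. If $\xi$ is a root of $P(x,1)$, then
$$F(t,\xi,1,y)=y^d+\lambda_0\xi^N+\lambda_1\xi^{N-1}+\lambda_2,$$
where the $\lambda_i$ depend only on $t$, and $\lambda_1=\delta^{d+2}t^M\neq0$. If the constant term is non-zero for some $\xi$, then this polynomial in $y$ has simple roots, and these give smooth points of $\cY_t$.

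Suppose that the constant term vanishes for $\xi=\sqrt c$, $\xi=-\sqrt c$ and $\xi=\zeta$. Since $N$ is odd, the first two equations give $\lambda_0=0$. The first and third then give $c^{(N-1)/2}=\zeta^{N-1}$, which is absurd. \eop

\medskip

The next two lemmas describe the degenerate fibres, first arithmetically and then geometrically.

\npar{Lemma.}\label{val} {\sl Let $v$ be a finite place of $k$, and let $t\in k$ satisfy $v(t)\geq0$ and $\delta(t)\neq0$. If $\cY_t(k_v)\neq\emptyset$, then $v(\delta(t))$ is divisible by $d$ or by $e$.}

\pf Put $m=v(\delta(t))$; we may assume $m>0$. Scale a $k_v$-point $(x:z:y)$ so that $\min(v(x),v(z))=0$. Then $y$ is integral, because $F$ is monic in $y$. So $v(\delta^{d+2}G)\geq(d+2)m$.

The other three terms of $F$ have valuations
$$d\,v(y),\qquad m+Nv(x),\qquad(d+1)m+Nv(z).$$
One of $x$ and $z$ is a unit, so the smallest of these is at most $(d+1)m$. As $F=0$, this minimum is attained at least twice. If the first number equals one of the others, then $d\mid m$. If the last two are equal, then $N\mid dm$, that is, $e\mid m$. \eop

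\npar{Definition.} Let $V\to\PP^1$ be a morphism of complex varieties and $a\in\PP^1(\CC)$. A {\sl disc of order $r$ above $a$} is a holomorphic map from a disc around $0\in\CC$ to $V$, whose composite with $V\to\PP^1$ sends $0$ to $a$ with ramification index $r$.

\npar{Lemma.}\label{discs} {\sl Above each zero of $\delta$, the surface $\cY$ has discs of orders $d$ and $e$.}

\pf The zeros of $\delta$ are simple, so $\delta$ is a local coordinate at each of them, and $t$ is locally a holomorphic function of $\delta$.

Substituting $\delta=\tau^d$ and $(x:z:y)=(1:0:\tau u)$ gives
$$\tau^{-d}F=u^d-1+O(\tau).$$
Substituting $\delta=\tau^e$ and $(x:z:y)=(\tau u:1:0)$ gives, since $e(d+1)=e+N$,
$$\tau^{-e-N}F=-u^N-1+O(\tau).$$
In both cases the right hand side is holomorphic in $(\tau,u)$ and has a simple root for $\tau=0$. The implicit function theorem provides a solution $u=u(\tau)$, and hence the disc. \eop

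\nsec{The surfaces $X_n$ and their fundamental group.}\label{surfaces}

\npar{Construction.}\label{constr} For an integer $n\geq1$, let $\cX_n\to\PP^1$ be the pull-back of $\cY\to\PP^1$ under the double cover
$$\psi_n:\PP^1\to\PP^1,\qquad w\longmapsto t=\frac{c^nw}{w^2-c}.$$
The branch points of $\psi_n$ satisfy $c^{2n}+4ct^2=0$. So $\psi_n$ is unramified above $0$, $\infty$ and the zeros of $\delta$. By \ref{fibres}, the fibre of $\cX_n$ above $w=0$ is $C$, the fibre above $w=\sqrt c$ is $\cY_\infty$, and $\cX_n$ is smooth along both.

The map $\cX_n\to\PP^1$ is proper and flat, and has a geometrically integral fibre. Hence its general fibre and its total space are geometrically integral. The singular locus of $\cX_n$ is closed and misses a whole fibre, so it lies in finitely many fibres.

Let $X_n\to\cX_n$ be a projective resolution of singularities over $\Q$ that is an isomorphism above the smooth locus. Then $X_n$ is a smooth projective geometrically integral surface. It is fibred over the $w$-line, with connected general fibre, and $C$ and $\cY_\infty$ are among its fibres.

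\medskip

The following criterion is well known (compare \cite{No}, \cite{Xi}). We give the argument in the form that we need.

\npar{Lemma.}\label{top} {\sl Let $g:V\to\PP^1$ be a surjective morphism from a smooth connected projective complex surface, with connected general fibre. Suppose that one fibre is simply connected, and that above every $a\in\PP^1(\CC)$ there are discs whose orders have greatest common divisor $1$. Then $V$ is simply connected.}

\pf Let $U\subseteq\PP^1(\CC)$ be the complement of a finite set that contains the critical values of $g$. Then $V_U=g^{-1}(U)$ is a fibre bundle over $U$ with connected fibre $\Gamma$, so the sequence
$$\pi_1(\Gamma)\to\pi_1(V_U)\to\pi_1(U)\to1$$
is exact. Also $\pi_1(V_U)\to\pi_1(V)$ is surjective, since $V\setminus V_U$ is a proper analytic subset of a manifold.

The simply connected fibre has a neighbourhood that deformation retracts onto it. As $g$ is proper, this neighbourhood contains all nearby fibres. So $\pi_1(\Gamma)$ has trivial image in $\pi_1(V)$, and we obtain a surjection $\theta:\pi_1(U)\to\pi_1(V)$.

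The group $\pi_1(U)$ is generated by small loops $\gamma_a$ around the points $a\notin U$. Take a disc of order $r$ above $a$. A small circle around its centre gives a loop in $V_U$ that is contractible in $V$ and projects to a conjugate of $\gamma_a^r$. So $\theta(\gamma_a)^r=1$. The available orders $r$ have greatest common divisor $1$, hence $\theta(\gamma_a)=1$. \eop

\npar{Theorem.}\label{uncond} {\sl For every $n\geq1$, the surface $X_n$ is simply connected, and $X_n(\A_k)^{\etBr}\neq\emptyset$.}

\pf We apply \ref{top}. The fibre $\cY_\infty$ is simply connected by \ref{fibres}(ii). Let $a\in\PP^1(\CC)$.

If $\psi_n(a)$ is not a zero of $\delta$, then the fibre of $\cX_n$ above $a$ has a smooth point by \ref{fibres}(iii). The map $\cX_n\to\PP^1$ is smooth at that point, so it has a local section, which is a disc of order $1$. If $\psi_n(a)$ is a zero of $\delta$, then $\psi_n$ is a local isomorphism at $a$. By \ref{discs}, $\cX_n$ has discs of the coprime orders $d$ and $e$ above $a$.

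After shrinking, each of these discs avoids the singular locus of $\cX_n$ outside its centre. By the valuative criterion of properness, it lifts to a disc of the same order in $X_n$. So $X_n$ is simply connected. It contains $C$, and the second claim follows from \ref{etale}. \eop

\nsec{Rational points.}\label{points}

\npar{Definition.}\label{defT} Let $T_\ell(k)$ be the set of $\lambda\in k\setminus\{0,1\}$ with the following property: for every finite place $v\nmid6$, each of the integers $v(\lambda)$ and $v(1-\lambda)$ is divisible by $d$ or by $e$. Note that $1/3\in T_\ell(k)$. Fix a place $v_c$ of $k$ above $c$.

\npar{Proposition.}\label{nopoints} {\sl If $1/3$ is an isolated point of $T_\ell(k)$ in the $v_c$-adic topology, then $X_n(k)=\emptyset$ for all sufficiently large $n$.}

\pf Suppose that $X_n$ has a $k$-point. Let $w\in\PP^1(k)$ be its image and put $t=\psi_n(w)$. Then $\cY_t(k)\neq\emptyset$. By \ref{propC} we have $t\neq0$, so $w\neq0,\infty$.

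Since $c$ is unramified in $k$, we have $v_c(c)=1$. The valuation of $w/(w^2-c)$ at $v_c$ equals $-v_c(w)$ if $v_c(w)\leq0$, and $v_c(w)-1$ otherwise. In both cases it is non-negative. Hence $t\in k$ and $v_c(t)\geq n$; in particular $\delta(t)\neq0$. Put
$$\lambda=\frac{1-t}{3(1+t)},\qquad\mbox{so that}\qquad1-\lambda=\frac{2(1+2t)}{3(1+t)}.$$

We claim that $\lambda\in T_\ell(k)$. Let $v\nmid6$ be a finite place. If $v(t)<0$, then $1-t$, $1+t$ and $1+2t$ have the same valuation, so $\lambda$ and $1-\lambda$ are units at $v$. If $v(t)\geq0$, then at most one of these three factors is a non-unit, since any two of them generate an ideal of $\Z[t]$ containing $6$. So $v(\lambda)$ and $v(1-\lambda)$ lie in $\{0,\pm v(\delta(t))\}$, and \ref{val} proves the claim.

Finally, $\lambda-1/3=-2t/(3(1+t))$ is non-zero and has valuation at least $n$ at $v_c$. For large $n$ this contradicts the hypothesis. \eop

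\npar{The $abc$ inequality.}\label{abc} For $\lambda\in k\setminus\{0,1\}$, define the height and the logarithmic radical by
\begin{align*}
h(\lambda)&=\sum_{\sigma:k\to\CC}\log\max(1,|\sigma\lambda|)+\sum_{v\nmid\infty}\max(0,-v(\lambda))\log\mathrm{N}v,\\
r(\lambda)&=\sum_{v(\lambda)\neq0\ \mathrm{or}\ v(1-\lambda)\neq0}\log\mathrm{N}v.
\end{align*}
We say that $k$ satisfies {\sl $abc$ with exponent $\kappa>0$} if there is a constant $B$ such that
$$h(\lambda)\leq\kappa\,r(\lambda)+B\qquad\mbox{for all }\lambda\in k\setminus\{0,1\}.$$
The $abc$ conjecture for $k$ asserts this for every $\kappa>1$. We say that $k$ satisfies {\sl weak $abc$} if it holds for at least one $\kappa$.

\npar{Lemma.}\label{finite} {\sl If $k$ satisfies $abc$ with exponent $\kappa$ and $d>3\kappa$, then $T_\ell(k)$ is finite.}

\pf Let $\lambda\in T_\ell(k)$, and let $v\nmid6$ contribute to $r(\lambda)$. Then one of $\lambda$, $1/\lambda$ and $1/(1-\lambda)$ has a pole at $v$, and the order of this pole is at least $d$. All three numbers have height $h(\lambda)+O(1)$, with a constant depending only on $k$. Therefore
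$$r(\lambda)\leq\frac3d\,h(\lambda)+O(1).$$
The $abc$ inequality now gives $(1-3\kappa/d)\,h(\lambda)\leq O(1)$, and Northcott's theorem applies. \eop

\npar{Theorem.}\label{main} {\sl Suppose that $k$ satisfies weak $abc$. Then there is a smooth projective geometrically integral simply connected surface $X$ over $k$ with
$$X(k)=\emptyset\qquad\mbox{and}\qquad X(\A_k)^{\Br}\supseteq X(\A_k)^{\etBr}\neq\emptyset.$$
More precisely, if $k$ satisfies $abc$ with exponent $\kappa$, and $\ell$ and $c$ are as in \ref{const} with $2\ell-1>3\kappa$, then one can take $X=X_n$ for any sufficiently large $n$.}

\pf Such $\ell$ and $c$ exist, since only finitely many primes ramify in $k$. By \ref{finite} the set $T_\ell(k)$ is finite, so all its points are isolated. The result follows from \ref{nopoints} and \ref{uncond}. \eop

\npar{Example.}\label{example} Let $k=\Q$, $\ell=3$ and $c=19$. Then $d=5$, $e=7$, $N=35$ and $M=89$. With
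\begin{gather*}
f(Y,Z)=(Y^3-19Z^3)(Y^2+YZ+Z^2),\qquad P=(x^2-19)f(x,1),\\
t=\frac{19^nw}{w^2-19},\qquad\delta=(1-t^2)(1+2t),
\end{gather*}
the surface $X_n$ is a smooth projective model of the following surface in the variables $w,x,y$:
$$y^5-\delta x^{35}-\delta^6+\delta^7\bigl(f(y,P)-y^5+x^{35}+1+t^{89}x^{34}+t^{88}\bigr)=0.$$
It is simply connected and has no Brauer--Manin obstruction, for every $n$. If $\Q$ satisfies $abc$ with some exponent $\kappa<5/3$, then it has no rational point for all but finitely many $n$.

\npar{Remark.} The product $X\times\PP^j$ is again simply connected, has no $k$-point and contains $C$. So \ref{etale} gives examples in every dimension at least two.

\nsec{Prescribing the fundamental group.}\label{other}

\medskip

We need a special case of the Bertini theorem of Altman and Kleiman \cite{AK}.

\npar{Lemma.}\label{bertini} {\sl Let $W$ be a smooth projective geometrically integral $k$-variety of dimension at least three that contains $C$, and let $H$ be an ample divisor on $W$. For all large $j$, some smooth divisor in $|jH|$, defined over $k$, contains $C$.}

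\pf For large $j$, the sheaf $\mathcal{I}_C(jH)$ is generated by its global sections. By Bertini's theorem, the divisor of a general section is smooth outside $C$.

At a geometric point $Q$ of $C$, the differentials of these sections span the annihilator of the tangent space $T_QC$. So the sections whose divisor is singular at $Q$ form a subspace of codimension $\dim W-\dim T_QC$. This is at least $2$ at the smooth points of $C$. At the finitely many singular points it is at least $1$, because $C$ embeds in a smooth surface. Hence a general section is also smooth along $C$. Since $k$ is infinite, we can choose such a section over $k$. \eop

\npar{Theorem.}\label{groups} {\sl Suppose that $k$ satisfies weak $abc$. Let $Z$ be a smooth projective geometrically integral $k$-variety with a $k$-point. Then there is a smooth projective geometrically integral surface $V$ over $k$, with ample canonical class, such that
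$$\pi_1(V(\CC))\cong\pi_1(Z(\CC)),\qquad V(k)=\emptyset,\qquad V(\A_k)^{\etBr}\neq\emptyset.$$}

\pf Replacing $Z$ by $Z\times\PP^1$, we may assume $\dim Z\geq1$. Let $z_0\in Z(k)$, let $X=X_n$ be as in \ref{main}, and put $W=X\times Z$. This variety has dimension at least three and contains $C\times\{z_0\}$.

Fix an ample divisor $H$ on $W$. Apply \ref{bertini} repeatedly until we reach a smooth surface $V\subseteq W$ containing $C\times\{z_0\}$. By the Lefschetz hyperplane theorem, each step preserves geometric connectedness and the fundamental group. Since $X$ is simply connected, the projection $V\to Z$ induces an isomorphism of fundamental groups. So $V(\A_k)^{\etBr}\neq\emptyset$ by \ref{etale}.

The other projection maps $V(k)$ into $X(k)=\emptyset$. Finally, the canonical class of $V$ is the restriction of $K_W+(j_1+j_2+\cdots)H$, where the $j_i$ are the degrees used. It is ample if these are large. \eop

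\npar{Remark.} Taking $Z$ to be a point gives simply connected examples with ample canonical class. Every finite group $\Pi$ occurs as well. Indeed, Serre \cite{Se} obtains a smooth projective variety with fundamental group $\Pi$ as a general complete intersection in $\PP^j/\Pi$ that avoids the non-free locus, for a linear action whose non-free locus has large codimension. One can use a sum of copies of the regular representation over $\Q$, and let the complete intersection pass through a chosen rational point of the free locus.

\nsec{Discussion of the hypothesis.}\label{discussion}

\medskip

The $abc$ inequality entered only through \ref{finite}. Leaving that lemma out, we obtain an unconditional statement.

\npar{Corollary.}\label{dich} {\sl Suppose that every smooth projective simply connected surface over $\Q$ with non-empty Brauer--Manin set has a rational point. Then for every odd prime $\ell$, the equation $a_1+a_2=a_3$ has infinitely many solutions in coprime non-zero integers such that, for every prime $p\geq5$ and every $i$, the exponent of $p$ in $a_i$ is divisible by $2\ell-1$ or by $2\ell+1$.}

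\pf By \ref{uncond} and the assumption, $X_n(\Q)\neq\emptyset$ for all $n$. By \ref{nopoints}, the set $T_\ell(\Q)$ is infinite. Write its elements as $a_1/a_3$ in lowest terms, and put $a_2=a_3-a_1$. \eop

\npar{Further remarks.} (i) The finiteness of $T_\ell(k)$ is a consequence of Campana's orbifold Mordell conjecture \cite{Ca}, and we need it for a single admissible $\ell$ only. If all valuations in \ref{defT} had to be divisible by the same integer $d\geq4$, finiteness would follow from Faltings's theorem, as in Darmon and Granville \cite{DG}. That argument rests on a finite cover of the base that becomes unramified on the surface. It is therefore not available for a simply connected surface, and this is why we need a height inequality.

(ii) The argument is effective in the constants of \ref{abc}. From $\kappa$ and $B$ one gets a bound for the heights of the elements of $T_\ell(k)$, and from that an admissible value of $n$.

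(iii) Our surfaces contain $C$, so they have closed points of coprime degrees and hence a zero-cycle of degree one. They do not contradict Colliot-Th\'el\`ene's conjecture that the Brauer--Manin obstruction is the only one for zero-cycles (see \cite{CS}).

\def\refname{\normalsize References}
{\footnotesize
\begin{thebibliography}{99}

\bibitem{AK} A.~B. Altman and S.~L. Kleiman, Bertini theorems for hypersurface sections containing a subscheme, {\it Comm. Algebra} 7 (1979), 775--790.

\bibitem{BeBi} D.~Berend and Y.~Bilu, Polynomials with roots modulo every integer, {\it Proc. Amer. Math. Soc.} 124 (1996), 1663--1671.

\bibitem{BB} M.~Bhargava and A.~Burungale, Hilbert's tenth problem over number fields, preprint (2026), arXiv:2612.08971, revised version.

\bibitem{Ca} F.~Campana, Fibres multiples sur les surfaces: aspects g\'eom\'etriques, hyperboliques et arithm\'etiques, {\it Manuscripta Math.} 117 (2005), 429--461.

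\bibitem{CPS} J.-L. Colliot-Th\'el\`ene, A.~P\'al and A.~N. Skorobogatov, Pathologies of the Brauer--Manin obstruction, {\it Math. Z.} 282 (2016), 799--817.

\bibitem{CS} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, {\it The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{DG} H.~Darmon and A.~Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, {\it Bull. London Math. Soc.} 27 (1995), 513--543.

\bibitem{Dem} C.~Demarche, Obstruction de descente et obstruction de Brauer--Manin \'etale, {\it Algebra Number Theory} 3 (2009), 237--254.

\bibitem{HSch} Y.~Harpaz and T.~M. Schlank, Homotopy obstructions to rational points, in {\it Torsors, \'etale homotopy and applications to rational points}, London Math. Soc. Lecture Note Ser. 405, 2013.

\bibitem{HS} Y.~Harpaz and A.~N. Skorobogatov, Singular curves and the \'etale Brauer--Manin obstruction for surfaces, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 765--778.

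\bibitem{KPS} S.~Kebekus, J.~V. Pereira and A.~Smeets, Failure of the Brauer--Manin principle for a simply connected fourfold over a global function field, via orbifold Mordell, {\it Duke Math. J.} 171 (2022), 3515--3591.

\bibitem{No} M.~V. Nori, Zariski's conjecture and related problems, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 16 (1983), 305--344.

\bibitem{Po01} B.~Poonen, The Hasse principle for complete intersections in projective space, in {\it Rational points on algebraic varieties}, Progr. Math. 199, 2001, 307--311.

\bibitem{Po10} B.~Poonen, Insufficiency of the Brauer--Manin obstruction applied to \'etale covers, {\it Ann. of Math.} 171 (2010), 2157--2169.

\bibitem{SW} P.~Sarnak and L.~Wang, Some hypersurfaces in $\PP^4$ and the Hasse-principle, {\it C. R. Acad. Sci. Paris} 321 (1995), 319--322.

\bibitem{Se} J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, in {\it Symposium internacional de topolog\'{\i}a algebraica}, Mexico City, 1958, 24--53.

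\bibitem{Sk99} A.~N. Skorobogatov, Beyond the Manin obstruction, {\it Invent. Math.} 135 (1999), 399--424.

\bibitem{Sk09} A.~N. Skorobogatov, Descent obstruction is equivalent to \'etale Brauer--Manin obstruction, {\it Math. Ann.} 344 (2009), 501--510.

\bibitem{Sm} A.~Smeets, Insufficiency of the \'etale Brauer--Manin obstruction: towards a simply connected example, {\it Amer. J. Math.} 139 (2017), 417--431.

\bibitem{St} L.~Stoppino, Fibrations of Campana general type on surfaces, {\it Geom. Dedicata} 155 (2011), 69--80.

\bibitem{Xi} G.~Xiao, $\pi_1$ of elliptic and hyperelliptic surfaces, {\it Internat. J. Math.} 2 (1991), 599--615.

\end{thebibliography}
}

\end{document}
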